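\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\title{\LARGE\scshape On the arithmetic of intersections of two\\ quadrics containing a curve of even genus}
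\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this paper we prove the following conjecture of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite[\S16]{CSS}, over every number field, for threefolds which contain a curve of even genus or a curve of degree not divisible by $4$.

\begin{conjecture}\label{conj}
A smooth intersection of two quadrics $X\subset\bbP^5_k$ over a number field $k$ has a $k$-point as soon as it has a $k_v$-point for every place $v$ of $k$.
\end{conjecture}

The corresponding conjecture in $\bbP^n_k$, $n\geq 6$, is now a theorem, even for smooth points on singular non-conical geometrically integral intersections. This is the work of \cite{CSS} for $n\geq 8$, of Heath-Brown \cite{HB} and Molyakov \cite{Mo} for $n=7$, and of Wei \cite{We} for $n=6$. Wei also shows that the Brauer--Manin obstruction is the only one for the singular intersections in $\bbP^5_k$. Conjecture \ref{conj} has been deduced from the finiteness of Tate--Shafarevich groups by Wittenberg \cite{Wi}, who also assumes Schinzel's hypothesis, and by Morgan and Skorobogatov \cite{MoSk}. The main unconditional results for an arbitrary number field cover the following cases:
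\begin{itemize}
\item[(a)] there is a pair of conjugate skew lines on $X$ \cite{CSS};
\item[(b)] there is a conic on $X$ (Salberger \cite{Sb});
\item[(c)] there is a line on $X$ over every $k_v$, and the discriminant curve of $X$ has a point of odd degree (Iyer and Parimala \cite{IP}).
\end{itemize}

Colliot-Th\'el\`ene \cite{CT} showed that (c) can be obtained from (b), and the proofs in \cite{Mo} and \cite{We} also rest on Salberger's results. It is enough to have a conic over an extension of odd degree. But in $\bbP^5_k$ there may be no such conic even when $X$ has a rational point (Remark \ref{example}). We replace Salberger's hypothesis by a weaker one which does not have this defect.

\begin{theorem}\label{main}
Let $X\subset\bbP^5_k$ be a smooth intersection of two quadrics over a number field $k$. Let $\Gamma$ be a smooth projective geometrically connected curve of genus $g$, let $\varphi\colon\Gamma\to X$ be a non-constant $k$-morphism, and put $d=\deg\varphi^*\cO(1)$. Suppose that $g$ is even or that $d$ is not divisible by $4$. Then the Hasse principle and weak approximation hold for $X$.
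\end{theorem}

Salberger's theorem is the case $(d,g)=(2,0)$. Theorem \ref{main} applies to geometrically rational curves of any degree, to all curves of genus $2$, and to sextics of genus $1$. Nothing is assumed about local points on $\Gamma$. The case of odd $d$ was known, since $X$ then contains a line \cite{HT}.

If $X(k)\neq\emptyset$, then $X$ is $k$-unirational \cite[2.3]{CSS}, so it receives a non-constant morphism from $\bbP^1_k$. We thus obtain an exact criterion: \emph{$X$ has a $k$-point if and only if it has points everywhere locally and receives a non-constant morphism from a curve of even genus.}

Theorem \ref{main} is the case $\cF=\varphi_*\cO_\Gamma$ of the next result, which also covers singular and reducible curves.

\begin{theorem}\label{sheaf}
Let $k$ and $X$ be as in Theorem \ref{main}. Suppose that there is a coherent sheaf $\cF$ on $X$ with Hilbert polynomial $\chi(\cF(n))=dn+c$, where $(d,c)\notin 4\bbZ\times 2\bbZ$. Then the Hasse principle and weak approximation hold for $X$.
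\end{theorem}

We do not prove Conjecture \ref{conj} in full. However, no further pair $(d,c)$ can be allowed in Theorem \ref{sheaf} without proving it. Indeed, every $X$ carries a linear section with $(d,c)=(4,0)$ and a point of degree at most $2$ \cite{CT}, and these produce sheaves with every possible Hilbert polynomial in $4\bbZ\times2\bbZ$.

There is also a version in which the curves are only given locally. Let $X$ be defined by $F=G=0$, and let $C$ be its discriminant curve, the smooth projective curve of genus $2$ given by $y^2=-\det(F+tG)$. We call a closed point $P$ of $C$ \emph{split} if the corresponding quadric of the pencil contains a plane defined over the residue field of $P$. The following result contains case (c).

\begin{theorem}\label{local}
Let $k$ and $X$ be as in Theorem \ref{main}. Suppose that there is a point $\xi\in\Pic^1_C(k)$ which, over each $k_v$, is the class of a divisor supported on split points. Then the Hasse principle and weak approximation hold for $X$.
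\end{theorem}

The proofs use the class $\alpha\in\Br(C)$ of the even Clifford algebra of the pencil. In \S2 we transform sheaves on $X$ into Clifford modules, by the construction underlying Kuznetsov's description of the derived category of $X$ \cite{Ku}. A Riemann--Roch computation shows that a sheaf as in Theorem \ref{sheaf} forces one of two things: $C$ has a split point of odd degree, or $\alpha$ has index at most $2$. In the first case we apply Salberger's theorem. In the second case the existence of a point on $X$ is governed by a divisor class on $C$ (\S4), for which we prove a local-global principle in \S3. The idea of approaching rational points on $X$ through the index of $\alpha$ is due to Iyer and Parimala \cite{IP}, who worked under the assumption that $X$ has lines everywhere locally.

\section{Curves on intersections of two quadrics in $\bbP^5$}

In this section $k$ is any field of characteristic $0$, and $X\subset\bbP^5_k$ is a smooth intersection of two quadrics, given by quadratic forms $F$, $G$ on $V=k^6$. We take $G$ of rank $6$ and put
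$$q=F+tG,\qquad f(t)=-\det(F+tG).$$
Since $X$ is smooth, $f$ is separable of degree $6$ and every form in the pencil has rank at least $5$. Let $\pi\colon C\to\bbP^1_k$ be the double cover given by $y^2=f(t)$. We write $q_m$ for the member of the pencil at a point $m$ of $\bbP^1_k$.

The pencil is a quadratic form $V\otimes\cO\to\cO(1)$ on $\bbP^1_k$. Let $\cB_0$ and $\cB_1$ be the even and odd parts of its Clifford algebra \cite[\S3]{Ku}. Then $\cB_1$ is a $\cB_0$-bimodule, and the filtrations by degree have the graded pieces
$$\Lambda^{2i}V\otimes\cO(-i)\quad(0\leq i\leq3)\qquad\text{and}\qquad\Lambda^{2i+1}V\otimes\cO(-i)\quad(0\leq i\leq2)$$
respectively. Moreover $\cB_0=\pi_*\cA$, where $\cA$ is an Azumaya algebra of degree $4$ on $C$ \cite[\S3]{Ku}. Let $\alpha\in\Br(C)$ be its class, and let $\ind(\alpha)\in\{1,2,4\}$ be its index over $k(C)$.

We recall some facts about forms of small rank (cf.\ \cite{La}). If $P$ is a point of $C$ above $m$ and $q_m$ has rank $6$, then $\alpha(P)$ is the restriction to $k(P)$ of the Clifford invariant of $q_m$. In particular $2\alpha=0$. Over $k(P)$ the form $q_m$ is similar to an Albert form. It is therefore isotropic if and only if $\alpha(P)$ has index at most $2$, and hyperbolic if and only if $\alpha(P)=0$. If $q_m$ has rank $5$, then $\alpha(P)$ is the class of the even Clifford algebra of its non-degenerate part. This class vanishes if and only if that part has Witt index $2$. In both cases we see that
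$$\text{a closed point $P$ is split if and only if $\alpha(P)=0$.}$$

\begin{theorem}\label{dich}
Let $\cF$ be a coherent sheaf on $X$ with Hilbert polynomial $dn+c$.
\begin{itemize}
\item[(i)] The index of $\alpha$ divides $2c-d$.
\item[(ii)] If $d\equiv2\pmod 4$ and $c$ is odd, then $C$ has a split point of odd degree.
\end{itemize}
In particular, if $(d,c)\notin4\bbZ\times2\bbZ$, then $\ind(\alpha)\leq2$ or $C$ has a split point of odd degree.
\end{theorem}

Let $G_0(\cB_0)$ be the Grothendieck group of coherent right $\cB_0$-modules. The rank and the Euler characteristic of the underlying sheaf on $\bbP^1_k$ are homomorphisms from $G_0(\cB_0)$ to $\bbZ$.

\begin{lemma}\label{transform}
For $\cF$ as in Theorem \ref{dich}, there is a class $\Phi(\cF)\in G_0(\cB_0)$ of rank $8(2c-d)$ and Euler characteristic $-4c$.
\end{lemma}

\begin{proof}
Left multiplication by the tautological vector is a homomorphism of right $\cB_0$-modules
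$$\cO_X(-1)\boxtimes\cB_0\longrightarrow\cO_X\boxtimes\cB_1$$
on $X\times\bbP^1_k$. Let $\cI$ be its image. Locally, trivialize $\cO_{\bbP^1}(1)$ and choose a basis $e_0,\dots,e_5$ of $V\otimes\cO_X$ such that $e_0$ generates $\cO_X(-1)$. The ordered monomials $e_I$ form a basis of the Clifford algebra, and $e_0^2=0$ because $F$ and $G$ vanish on $X$. Hence $\cI$ is locally free, with basis the $e_0e_I$ for $I\subset\{1,\dots,5\}$ of even cardinality. The filtration of $\cB_1$ therefore induces a filtration of $\cI$ with graded pieces
$$\big(\Lambda^{2i}\cW\big)(-1)\boxtimes\cO_{\bbP^1}(-i),\qquad i=0,1,2,$$
where $\cW=(V\otimes\cO_X)/\cO_X(-1)$.

The bundle $(\Lambda^j\cW)(-1)$ has rank $\binom5j$ and determinant $\cO_X\big(-\binom4j\big)$. As the support of $\cF$ has dimension at most $1$, the Riemann--Roch theorem gives
$$\chi\big(X,\cF\otimes(\Lambda^j\cW)(-1)\big)=\binom5jc-\binom4jd.$$
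For $j=0,2,4$ these numbers are $c-d$, $10c-6d$ and $5c-d$.

Let $p_1$, $p_2$ be the projections of $X\times\bbP^1_k$, and put
$$\Phi(\cF)=\sum_i(-1)^i\big[R^ip_{2*}(p_1^*\cF\otimes\cI)\big]\in G_0(\cB_0).$$
Its image in the Grothendieck group of $\bbP^1_k$ is
$$(c-d)[\cO]+(10c-6d)[\cO(-1)]+(5c-d)[\cO(-2)].$$
This has rank $16c-8d$ and Euler characteristic $(c-d)-(5c-d)=-4c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
The generic fibre $B$ of $\cB_0$ is a central simple algebra of degree $4$ over $k(C)$. A simple $B$-module has dimension $4\ind(\alpha)$ over $k(C)$, and so $8\ind(\alpha)$ over $k(t)$. Thus $8\ind(\alpha)$ divides the rank of $\Phi(\cF)$, which proves (i).

For (ii), write $2c-d=4a$ with $a\in\bbZ$. Let $Y\subset X$ be the section by a general $\bbP^3_k$, so that $\cO_Y$ has Hilbert polynomial $4n$. By Lemma \ref{transform} the class
$$z=\Phi(\cF)+a\,\Phi(\cO_Y)$$
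has rank $0$ and Euler characteristic $-4c\equiv4\pmod8$. Its image in $G_0(B)\cong\bbZ$ is zero. By the localization sequence for Grothendieck groups, $z$ is an integral combination of classes of modules with finite support, hence of simple ones. Such a simple module is a simple module over the fibre of $\cA$ at a closed point $P$ of $C$. Its Euler characteristic is its dimension over $k$, which equals
$$4\cdot\ind(\alpha(P))\cdot[k(P):k].$$
These numbers cannot all be divisible by $8$. There is therefore a point $P$ of odd degree at which $\ind(\alpha(P))$ is odd. Since this index divides $4$, we have $\alpha(P)=0$.

Finally, let $(d,c)\notin4\bbZ\times2\bbZ$. If $4\nmid 2c-d$, then $\ind(\alpha)\leq2$ by (i). Otherwise $c$ is odd and $d\equiv2\pmod4$, so (ii) applies.
\end{proof}

\section{Split divisors on the discriminant curve}

We call a divisor on $C$ \emph{split} if all points of its support are split. Let $N(k)\subset\Pic_C(k)$ be the group of classes of split divisors, and let $\kappa$ be the class of $\pi^*(\infty)$. The approximation argument of this section is a simple instance of the method used by Colliot-Th\'el\`ene \cite{CT0} and Frossard \cite{Fr} for zero-cycles on Severi--Brauer fibrations over curves.

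\begin{lemma}\label{loc}
Let $k$ be a local field of characteristic $0$ and suppose that $X(k)\neq\emptyset$.
\begin{itemize}
\item[(i)] There is a non-empty open set of $t_0\in k$ for which $q_{t_0}$ has rank $6$ and Witt index at least $2$. For such $t_0$ the divisor $\pi^*(t_0)$ is split.
\item[(ii)] The effective split divisors of degree $n$ form an open subset of $(\Sym^nC)(k)$.
\item[(iii)] If $\xi\in N(k)$, then $\xi+2n\kappa$ is the class of an effective split divisor for all large $n$.
\item[(iv)] The group $N(k)$ contains $\kappa$, and the class of $2D$ for every divisor $D$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A line which meets $X$ in two points and is not contained in $X$ lies on exactly one quadric of the pencil. For a general pair of points of $X$ this quadric is smooth, since a general line on a smooth quadric of the pencil meets $X$ in two distinct points. By the implicit function theorem $X(k)$ is Zariski dense in $X$. Hence some smooth quadric of the pencil contains a $k$-line, and its form has Witt index at least $2$. The same holds for nearby forms, as they are isometric to it. Such a form $q_{t_0}$ becomes hyperbolic over $k(\sqrt{f(t_0)})$, so $\pi^*(t_0)$ is split.

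(ii) There are only finitely many extensions $E\subset\bar k$ of $k$ of degree at most $n$. For each of them the evaluation map $\alpha\colon C(E)\to\Br(E)$ is locally constant, so the set where it is non-zero is compact. Let $Z\subset C(\bar k)$ be the union of these sets. It is compact, and consists precisely of the geometric points above the non-split closed points of degree at most $n$. The effective divisors whose support avoids $Z$ form an open set.

(iii) Let $\Sigma$ be the image of the set of effective split divisors in the compact group $\Pic_C(k)/2\kappa\bbZ$. It contains $0$ and is closed under addition. By (i), each element of $\Sigma$ comes from a split divisor of some degree $n\geq3$. For $n\geq3$ the morphism $\Sym^nC\to\Pic^n_C$ is smooth, and hence open on $k$-points. Thus $\Sigma$ is open by (ii).

Let $s\in\Sigma$. By compactness, some multiple $js$ with $j\geq1$ lies in the neighbourhood $-\Sigma$ of $0$. Then $-s=(j-1)s+(-js)\in\Sigma$. So $\Sigma$ is an open subgroup, and it must be the image of $N(k)$. Each $\xi\in N(k)$ therefore differs from the class of an effective split divisor by a multiple of $2\kappa$. We conclude by adding multiples of $2\pi^*(t_0)$.

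(iv) We have $\kappa\in N(k)$ by (i). Hence $N(k)$ is the inverse image of $\Sigma$, and it is open and closed. Let $P$ be a non-split closed point. Then $k(P)$ is not complex, so it has a quadratic extension $E$, and $E$ kills the $2$-torsion class $\alpha(P)$. There are points $P'\in C(E)$ arbitrarily close to $P$ whose residue field is $E$. Those close enough to $P$ define split closed points, and as divisors they tend to $2P$. Hence the class of $2P$ lies in $N(k)$.
\end{proof}

\begin{theorem}\label{split}
Let $k$ be a number field and suppose that $X(k_v)\neq\emptyset$ for all $v$. Let $D$ be a divisor on $C$ whose class lies in $N(k_v)$ for all $v$. Then for large $n$ the divisor $D+2n\pi^*(\infty)$ is linearly equivalent to an effective split divisor.
\end{theorem}

\begin{proof}
Choose a finite set $S$ of places, containing the archimedean ones, such that $\cA$ extends to an Azumaya algebra on a projective model of $C$ over the ring of $S$-integers. If $v\notin S$, then every closed point of $C_{k_v}$ is split, because the ring of integers of a $p$-adic field has trivial Brauer group.

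Let $n$ be large. By Lemma \ref{loc}(iii), the linear system $|D+2n\pi^*(\infty)|$ has a split member $D_v$ over $k_v$ for each $v\in S$. This system is a projective space over $k$, so it has a member $D'$ over $k$ which is as close as we wish to $D_v$ for each $v\in S$. By Lemma \ref{loc}(ii), $D'$ is then split over $k_v$ for $v\in S$, and hence for all $v$. For each point $P$ in the support of $D'$, the class $\alpha(P)$ thus vanishes at all places of $k(P)$. It is zero by the Albert--Brauer--Hasse--Noether theorem.
\end{proof}

\section{Intersections of two quadrics with $\ind(\alpha)\leq2$}

We shall use the following result (\cite{Br}, cf.\ also \cite[\S2]{CT}).

\begin{theorem*}[Amer, Brumer]
The forms $F$ and $G$ have a common non-trivial zero over $k$ if and only if $F+tG$ is isotropic over $k(t)$.
\end{theorem*}

Combined with Springer's theorem on extensions of odd degree, it shows that $X$ has a $k$-point whenever it has a point over such an extension.

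\begin{theorem}\label{index}
Let $k$ be a number field. Suppose that $X(k_v)\neq\emptyset$ for all $v$ and that $\ind(\alpha)\leq2$. Then $X(k)\neq\emptyset$.
\end{theorem}

Assume for a contradiction that $q$ is anisotropic over $k(t)$. Since $\ind(\alpha)\leq2$, it becomes isotropic over $k(C)=k(t)(\sqrt f)$. It therefore has a subform similar to $\langle1,-f\rangle$ \cite[VII.3.1]{La}. The orthogonal complement has rank $4$ and square determinant. Hence $q$ is similar to
\begin{equation}\label{dec}
h\langle1,-f\rangle\perp-n_Q,
\end{equation}
where $h\in k(t)^*$ and $n_Q$ is the norm form of a quaternion algebra $Q$ over $k(t)$. On comparing Clifford invariants we see that $Q$ restricts to $\alpha$ over $k(C)$.

We write $H^i(\cdot)$ for Galois cohomology with coefficients in $\bbZ/2$. Let $E$ be $k$ or one of its completions. For $\nu\in E(C)^*$, let $N\nu\in E(t)^*$ be its norm, and put
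$$\eta(\nu)=(hN\nu)\cup[Q]\in H^3(E(t)).$$
A non-zero element $u$ is a value of $n_Q$ if and only if $(u)\cup[Q]=0$ \cite[12.2]{MS}. The non-zero values of $h\langle1,-f\rangle$ are the $hN\nu$. So \eqref{dec} gives
\begin{equation}\label{crit}
q\text{ is isotropic over }E(t)\iff\eta(\nu)=0\text{ for some }\nu\in E(C)^*.
\end{equation}

For each closed point $m$ of $\bbP^1_E$ there is a residue map $\partial_m\colon H^3(E(t))\to H^2(E(m))$. The kernel of $\partial=(\partial_m)_m$ is $H^3(E)$, and residues are compatible with corestriction \cite[\S\S7--9]{Se}. Define a homomorphism
$$\rho\colon\Div(C_E)\longrightarrow\bigoplus_mH^2(E(m))$$
by sending a closed point $P$ above $m$ to $\cores_{E(P)/E(m)}\alpha(P)$. Both $\partial$ and $\rho$ commute with extension of the ground field. The projection formula gives $\eta(\nu)=\eta(1)+\cores\big((\nu)\cup\alpha\big)$. As $\alpha$ is unramified on $C$, we obtain
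\begin{equation}\label{res}
\partial\eta(\nu)=\partial\eta(1)+\rho(\dv\nu).
\end{equation}

\begin{claim}\label{kernel}
The kernel of $\rho$ is generated by $2\Div(C_E)$, the fibres $\pi^*(m)$ and the split points.
\end{claim}

\begin{proof}
We may consider one $m$ at a time. If $\pi^*(m)=P$, then $\alpha(P)$ is the restriction of a class in $H^2(E(m))$ to a quadratic extension, so $\rho(P)=0$. If $\pi^*(m)=P+P'$ with $P\neq P'$, then $\rho(P)=\alpha(P)$ and $\rho(P')=\alpha(P')$ are both equal to the Clifford invariant of $q_m$. If $\pi^*(m)=2P$, then $\rho(P)=\alpha(P)$. The claim follows in each case.
\end{proof}

\begin{claim}\label{image}
There is a divisor $D$ on $C$, defined over $k$, such that $\rho(D)=\partial\eta(1)$.
\end{claim}

\begin{proof}
Fix a closed point $m$ of $\bbP^1_k$. Let $K_m$ be the completion of $k(t)$ at $m$, with valuation $v_m$. The $m$-component of \eqref{res} is valid for $\nu\in(k(C)\otimes_{k(t)}K_m)^*$. It is therefore enough to find such a $\nu$ with $\partial_m\eta(\nu)=0$. If $q$ is isotropic over $K_m$, there is even one with $\eta(\nu)=0$, by the argument which gave \eqref{crit}.

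Suppose that $q$ is anisotropic over $K_m$. The ranks of its two residue forms are then independent of the diagonalization \cite[VI.1]{La}, and a similarity at most interchanges them. They are $6,0$ or $5,1$, because the discriminant of the pencil has simple zeros. If $Q$ were ramified at $m$, then $n_Q$ would contribute $2$ to each of these ranks, which is impossible. Hence $Q$ is unramified, $n_Q$ contributes $4,0$, and
$$\partial_m\eta(\nu)=v_m(hN\nu)\,[Q(m)].$$
If $v_m(h)$ is even, we take $\nu=1$. If $v_m(h)$ is odd, then so is $v_m(f)$, since otherwise \eqref{dec} would have residue forms of ranks $4,2$. In this case we take $\nu=\sqrt f$.
\end{proof}

We now complete the proof of Theorem \ref{index}. Let $v$ be a place of $k$. As $X(k_v)\neq\emptyset$, there is by \eqref{crit} a function $\nu_v\in k_v(C)^*$ with $\eta(\nu_v)=0$. By \eqref{res} and Claim \ref{image}, the divisor $D+\dv\nu_v$ lies in the kernel of $\rho$ over $k_v$. Claim \ref{kernel} and Lemma \ref{loc}(iv) then show that the class of $D$ lies in $N(k_v)$.

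By Theorem \ref{split} there are a split divisor $D'$, an integer $n$ and a function $\nu\in k(C)^*$ such that
$$D+2n\pi^*(\infty)+\dv\nu=D'.$$
On applying $\rho$ we find that $\partial\eta(\nu)=0$. Thus $\eta(\nu)$ is a constant class $\eta_0\in H^3(k)$.

By a theorem of Tate, $H^3(k)$ injects into the product of the groups $H^3(k_v)$ over the real places. Let $v$ be real. Choose $t_0\in k_v$ as in Lemma \ref{loc}(i), avoiding the finitely many values at which $N\nu$ or the similarity between $q$ and \eqref{dec} does not specialize well. The image of $\eta_0$ in $H^3(k_v)$ is
$$\big((hN\nu)(t_0)\big)\cup[Q(t_0)].$$
It vanishes if $Q(t_0)$ is split. If not, then $-n_{Q(t_0)}$ is negative definite of rank $4$. Since \eqref{dec} has Witt index at least $2$ at $t_0$, the form $h(t_0)\langle1,-f(t_0)\rangle$ is positive definite. Hence $(hN\nu)(t_0)>0$, and the image of $\eta_0$ vanishes again.

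We conclude that $\eta(\nu)=0$. By \eqref{crit} the form $q$ is isotropic over $k(t)$, contrary to our assumption. The theorem of Amer and Brumer now gives Theorem \ref{index}. \qed

\section{The Hasse principle in $\bbP^5$}

A smooth intersection of two quadrics in $\bbP^5_k$ with a $k$-point satisfies weak approximation \cite[3.11]{CSS}. We may therefore assume that $X(k_v)\neq\emptyset$ for all $v$, and we only have to find a $k$-point. We need Salberger's result \cite[Theorem 1.4]{Sb}.

\begin{theorem*}[Salberger]
Over a number field, the Hasse principle holds for every smooth intersection of two quadrics in $\bbP^5$ on which there is a smooth conic.
\end{theorem*}

\begin{lemma}\label{odd}
If $C$ has a split point $P$ of odd degree, then $X(k)\neq\emptyset$.
\end{lemma}

\begin{proof}
Over $E=k(P)$, some quadric of the pencil contains a plane $\Pi$. The smooth threefold $X$ contains no plane, so $X_E\cap\Pi$ is a conic. If this conic is singular, its singular locus is a linear space and has an $E$-point. If it is smooth, Salberger's theorem gives $X(E)\neq\emptyset$. In both cases $X(k)\neq\emptyset$, since $[E:k]$ is odd.
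\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{sheaf}]
Let $\cF$ be as in Theorem \ref{sheaf}. By Theorem \ref{dich}, either $\ind(\alpha)\leq2$ or $C$ has a split point of odd degree. We apply Theorem \ref{index} in the first case and Lemma \ref{odd} in the second.

In the situation of Theorem \ref{main}, the sheaf $\varphi_*\cO_\Gamma$ has Hilbert polynomial $dn+1-g$, and $(d,1-g)\notin4\bbZ\times2\bbZ$. So Theorem \ref{sheaf} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
The obstruction to representing $\xi$ by a divisor over $k$ lies in $\Br(k)$. It vanishes everywhere locally, so $\xi$ is the class of a divisor $D$ of degree $1$. Theorem \ref{split} gives a split divisor of odd degree, and its support contains a point of odd degree. We conclude by Lemma \ref{odd}.
\end{proof}

If $X$ contains a line over $k_v$, then $\alpha$ vanishes on $C_{k_v}$ by Theorem \ref{dich}(i), so all closed points of $C_{k_v}$ are split. This is why Theorem \ref{local} contains case (c) of the introduction.

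\begin{remark}\label{example}
We show that the hypothesis of Theorem \ref{main} is strictly weaker than the existence of a conic over an extension of odd degree. Let
$$f_0(t)=2(t^3-t)^2+3(t^2+1),\qquad p=f_0/2.$$
The polynomial $p$ is monic and separable. Let $\theta$ be the class of $t$ in $L=\bbQ[t]/(p)$, and let $X\subset\bbP(L)=\bbP^5_\bbQ$ be defined by the pencil
$$q(x)=\Tr_{L/\bbQ}\left(\frac{\theta(\theta-1)(t-\theta)\,x^2}{p'(\theta)}\right).$$
By Euler's identities, $\Tr(\theta^j/p'(\theta))$ is $0$ for $0\leq j\leq4$ and $1$ for $j=5$. It follows that $x=1$ is a rational point of $X$, and that
$$f(t)=p(0)p(1)p(t)=\tfrac94f_0(t).$$
So $X$ is smooth and $\bbQ$-unirational, and it receives a curve of genus $0$.

Let $E/\bbQ_3$ be an extension of odd degree, with normalized valuation $w$. Then $w(3)$ is odd, and $2=-1$ is not a square in the residue field. If $t\in E$ is integral, then $w(3(t^2+1))=w(3)$ is odd. Hence $f_0(t)$ either has odd valuation or is twice a non-zero square. If $t$ is not integral, then $f_0(t)$ is twice a non-zero square. The leading coefficient of $f_0$ is $2$. Thus $C(E)=\emptyset$, and $C$ has no point of odd degree over $\bbQ$.

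The plane of a conic on $X$ lies on a quadric of the pencil. That quadric is singular or hyperbolic, and so gives a point of $C$ over the field of definition of the conic. Hence $X$ contains no conic over any extension of $\bbQ$ of odd degree.
\end{remark}

\begin{thebibliography}{MoSk}

\bibitem[Br]{Br} A. Brumer, \emph{Remarques sur les couples de formes quadratiques}, C. R. Acad. Sci. Paris S\'er. A \textbf{286} (1978), 679--681.

\bibitem[CT1]{CT0} J.-L. Colliot-Th\'el\`ene, \emph{Principe local-global pour les z\'ero-cycles sur les surfaces r\'egl\'ees}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem[CT2]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Retour sur l'arithm\'etique des intersections de deux quadriques}, with an appendix by A. Kuznetsov, J. reine angew. Math. (2024), arXiv:2208.04121.

\bibitem[CSS]{CSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces I, II}, J. reine angew. Math. \textbf{373} (1987), 37--107, and \textbf{374} (1987), 72--168.

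\bibitem[Fr]{Fr} E. Frossard, \emph{Obstruction de Brauer--Manin pour les z\'ero-cycles sur des fibrations en vari\'et\'es de Severi--Brauer}, J. reine angew. Math. \textbf{557} (2003), 81--101.

\bibitem[HT]{HT} B. Hassett and Yu. Tschinkel, \emph{Rationality of complete intersections of two quadrics over nonclosed fields}, with an appendix by J.-L. Colliot-Th\'el\`ene, Enseign. Math. \textbf{67} (2021), 1--44.

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{Zeros of pairs of quadratic forms}, J. reine angew. Math. \textbf{739} (2018), 41--80.

\bibitem[IP]{IP} J. N. Iyer and R. Parimala, \emph{Period-index problem for hyperelliptic curves}, with an appendix by S. Ramanan, arXiv:2201.12780.

\bibitem[Ku]{Ku} A. Kuznetsov, \emph{Derived categories of quadric fibrations and intersections of quadrics}, Adv. Math. \textbf{218} (2008), 1340--1369.

\bibitem[La]{La} T. Y. Lam, \emph{Introduction to quadratic forms over fields}, Graduate Studies in Mathematics 67, Amer. Math. Soc., 2005.

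\bibitem[MS]{MS} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 1011--1046.

\bibitem[Mo]{Mo} A. Molyakov, \emph{Le principe de Hasse pour les intersections de deux quadriques dans $\bbP^7$}, arXiv:2305.00313.

\bibitem[MoSk]{MoSk} A. Morgan and A. N. Skorobogatov, \emph{Hasse principle for intersections of two quadrics via Kummer surfaces}, arXiv:2407.16459.

\bibitem[Sb]{Sb} P. Salberger, \emph{On the arithmetic of intersections of two quadrics containing a conic} (1993), arXiv:2305.02289.

\bibitem[Se]{Se} J.-P. Serre, \emph{Cohomological invariants, Witt invariants, and trace forms}, in: Cohomological invariants in Galois cohomology, University Lecture Series 28, Amer. Math. Soc., 2003.

\bibitem[We]{We} D. Wei, \emph{Intersections of two quadrics in $\mathbf P^5$ and $\mathbf P^6$}, arXiv:2612.12782.

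\bibitem[Wi]{Wi} O. Wittenberg, \emph{Intersections de deux quadriques et pinceaux de courbes de genre 1}, Lecture Notes in Mathematics 1901, Springer, 2007.

\end{thebibliography}

\end{document}
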